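\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\pd}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cub}[1]{\langle #1\rangle}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bX}{\mathbf{X}}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}

\title{\bf The sharp bound on the number of bound states of the
three-dimensional relativistic Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The operator $\sqrt{-\Delta}-V$ in $L^2(\R^3)$ is shown to have at most
$\frac{1}{2\pi^2}\int V_+^3\,dx$ negative eigenvalues. This gives the
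optimal constant in the Cwikel-Lieb-Rozenblum type inequality of Daubechies.
As an application we obtain sharp bounds for the Robin Laplacian in a
half-space and for all conformal Steklov eigenvalues of the
four-dimensional ball.
\end{abstract}

\section{Introduction}

In dimensions $d\geq 3$ the number of negative eigenvalues of $-\Delta-V$ is
at most a constant times $\int V_+^{d/2}\,dx$, see \cite{C,L1,R}. In 1983
Daubechies \cite{D} proved the counterpart of this bound for the
relativistic kinetic energy. In three dimensions it reads
\begin{equation}\label{daub}
N(\sqrt{-\Delta}-V)\,\leq\, L\int_{\R^3}V_+(x)^3\,dx\,,
\end{equation}
where $N(\cdot)$ counts the negative eigenvalues with multiplicity. Let $L$
be the smallest possible constant. The strong coupling limit shows that
$L\geq L^{cl}:=1/(6\pi^2)$. A better lower bound comes from the first bound
state. Indeed, \eqref{daub} forces the operator to be non-negative whenever
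the right side is less than one, and this is a Sobolev inequality, whose best
constant is known from \cite{L2}. In this way Frank and Laptev \cite{FL}
obtained $L\geq 3L^{cl}$.

The known upper bounds are almost twice as large. The proof in \cite{D} gives
$L\leq 6.08\,L^{cl}$. The factor was lowered to $5.771$ by Hundertmark,
Kunstmann, Ried and Vugalter \cite{HKRV}, and to $5.704$ by Carvalho Corso
and Ried \cite{CR}, who also showed that the method of \cite{HKRV} can give no
more. To our knowledge this is the best value in the literature.

Whether the optimal constant in such an inequality is produced by a single
bound state is a question that goes back to Lieb and Thirring \cite{LT}, see
also \cite{GGM}. For positive moments of the eigenvalues of $-\Delta-V$ it has
recently been settled in dimension one \cite{RS,O}, and for small moments in
dimension two \cite{X}. Optimizers of the finite-rank versions of the
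inequalities are studied in \cite{FGL} and, for fractional operators, in
\cite{LZ}.

\vspace{0.15cm}

Here we answer the question for \eqref{daub} by proving that $L=3L^{cl}$. The
proof has two independent parts. First, a fixed point argument converts $n$
bound states into a harmonic function on the unit ball of $\R^4$ with values
in the positive definite $n\times n$ matrices. Second, such functions are shown
to obey a matrix version of the sharp Sobolev trace inequality, in which the
constant is multiplied by $n$.

\vspace{0.15cm}

The result is stated in section \ref{results} as Theorem \ref{main} and
proved in section \ref{proof}. The two parts just described are Lemmata
\ref{square} and \ref{matrix}. Section \ref{appl} deals with Robin and
Steklov problems.

\section{Main results}\label{results}

Let $V\in L^3(\R^3)$ be real-valued. Then $V$ is form-compact relative to
$\sqrt{-\Delta}$, and we define $\sqrt{-\Delta}-V$ through the closed form
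$$
\|(-\Delta)^{1/4}u\|^2-\int_{\R^3}V|u|^2\,dx\,,\qquad u\in H^{1/2}(\R^3)\,.
$$
We write $d\xi$ for the surface measure on $\Sp^3\subset\R^4$ and
$d\sigma=d\xi/(2\pi^2)$ for its normalization. The open unit ball of $\R^4$ is
denoted by $\B$. All matrices are real, and inequalities between symmetric
matrices are meant in the sense of quadratic forms.

\begin{Theorem}\label{main}
For every real-valued $V\in L^3(\R^3)$,
\begin{equation}\label{sharp}
N(\sqrt{-\Delta}-V)\,\leq\,\frac{1}{2\pi^2}\int_{\R^3}V_+(x)^3\,dx\,.
\end{equation}
The constant is optimal. More precisely, for each $n\geq1$ the infimum of the
right side over all $V$ with at least $n$ negative eigenvalues equals $n$.
\end{Theorem}

\begin{Remark}
The infimum is approached by $n$ distant copies of the potential
$2\alpha/(1+|x|^2)$ with $\alpha\downarrow1$. Thus no arrangement of $n$ bound
states is cheaper than $n$ separate wells.
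\end{Remark}

\begin{Remark}
The analogous statement is false in dimensions $d\geq6$, by the argument of
\cite{GGM}. The potential $\alpha(d-1)/(1+|x|^2)$ is optimal for one bound
state as $\alpha\downarrow 1$. It has at least $d+2$ bound states once
$\alpha>\frac{d+1}{d-1}$, and $(\frac{d+1}{d-1})^d<d+2$ for $d\geq6$.
\end{Remark}

\begin{Corollary}\label{moments}
Let $\gamma>0$ and let $-\lambda_j$ be the negative eigenvalues of
$\sqrt{-\Delta}-V$. Then
$$
\sum_j\lambda_j^\gamma\,\leq\,
\frac{3}{\pi^2(\gamma+1)(\gamma+2)(\gamma+3)}\int_{\R^3}V_+^{\gamma+3}\,dx\,.
$$
\end{Corollary}

\begin{proof}
The left side is at most
$\gamma\int_0^\infty t^{\gamma-1}N(\sqrt{-\Delta}-(V-t)_+)\,dt$. Insert
\eqref{sharp} and integrate in $t$.
\end{proof}

\noindent This constant is three times the semi-classical one. For
$\gamma\geq1$ a smaller constant follows from \cite{CR}.

\section{Proof of Theorem \ref{main}}\label{proof}

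By the variational principle we may assume $V\geq0$. According to the
Birman-Schwinger principle, $N(\sqrt{-\Delta}-V)$ is the number of eigenvalues
larger than $1$ of the operator with kernel
$(2\pi^2)^{-1}V(x)^{1/2}|x-x'|^{-2}V(x')^{1/2}$. Let $x\mapsto\xi\in\Sp^3$ be the
inverse stereographic projection and put $j(x)=2/(1+|x|^2)$. Then
$|\xi-\xi'|^2=j(x)j(x')|x-x'|^2$ and $d\xi=j^3dx$. Setting $W(\xi)=V(x)/j(x)$,
we see that the Birman-Schwinger operator is unitarily equivalent to
$G_W=W^{1/2}GW^{1/2}$ in $L^2(\Sp^3,d\sigma)$, where
$$
(Gf)(y)=\int_{\Sp^3}\frac{f(\eta)}{|y-\eta|^2}\,d\sigma(\eta)\,.
$$
Moreover, $\int W^3d\sigma=(2\pi^2)^{-1}\int V^3dx$. So we have to show that
\begin{equation}\label{goal}
G_W\text{ has at least $n$ eigenvalues larger than }1
\quad\Longrightarrow\quad\int_{\Sp^3}W^3\,d\sigma\geq n\,.
\end{equation}
By the Hardy-Littlewood-Sobolev inequality $G$ maps $L^{3/2}$ boundedly into
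$L^3$. Hence $G_W$ is norm continuous in $W\in L^3$, and it suffices to treat
continuous $W>0$.

We shall use the formula for $Gf$ at all $y\in\overline\B$, and also for
matrix-valued $f$. If $f$ is a spherical harmonic of degree $\ell$, then
$(Gf)(r\xi)=r^\ell f(\xi)/(\ell+1)$. Thus for smooth $f$ the function $Gf$ is
harmonic in $\B$, smooth on $\overline\B$, and
\begin{equation}\label{bc}
(1+\pd_r)\,Gf=f\quad\text{on }\Sp^3\,.
\end{equation}

Our first lemma is finite-dimensional. It concerns kernels of the form
$1/(1-\langle x,y\rangle)$, the complete Nevanlinna-Pick kernels of \cite{AM}.
The use of a fixed point theorem in its proof is reminiscent of Ky Fan's
approach \cite{F} to invariant subspaces in spaces with an indefinite metric.

\begin{Lemma}\label{finite}
Let $\xi_1,\dots,\xi_M$ be unit vectors, let $t_1,\dots,t_M>0$ and $0<r<1$.
Suppose that the matrix
$$
K_{\alpha\beta}=\frac{t_\alpha t_\beta}{1-r\,\xi_\alpha\cdot\xi_\beta}
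$$
has at least $n$ eigenvalues $\geq1$. Then there are vectors $g_1,\dots,g_M$
spanning $\R^n$ such that
\begin{equation}\label{subsol}
g_\alpha g_\alpha^T\,\leq\,\sum_\beta K_{\alpha\beta}\,g_\beta g_\beta^T\,,
\qquad\alpha=1,\dots,M\,.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\odot$ denote the entrywise product. By Schur's theorem, entrywise
multiplication by a positive semi-definite matrix preserves inequalities
between symmetric matrices. The matrix
$B_{\alpha\beta}=r\,\xi_\alpha\cdot\xi_\beta$ is positive semi-definite, and
hence so is $K$. Furthermore, $B\odot I=rI$ and $K-B\odot K=tt^T\geq0$.

Consider the non-empty compact convex set
$$
\mathcal S=\{S=S^T:\ 0\leq S\leq I,\ S\leq K\}\,.
$$
For $S\in\mathcal S$ we have $0\leq B\odot S\leq rI$ and $B\odot S\leq K$. Put
$$
Q=(I-B\odot S)^{1/2},\qquad R=Q^{-1}(I-K)Q^{-1},\qquad \Psi(S)=I-QR_+Q\,.
$$
Since $I-K\leq Q^2$, we have $R\leq I$. The inequalities $0\leq R_+\leq I$ and
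$R_+\geq R$ now give
$$
B\odot S\leq\Psi(S)\leq I\,,\qquad \Psi(S)\leq K\,.
$$
Thus $\Psi$ is a continuous map of $\mathcal S$ into itself. By Sylvester's
law of inertia $R$ has at least $n$ non-positive eigenvalues, so that
$\dim\ker(I-\Psi(S))\geq n$. Brouwer's theorem therefore provides
$S\in\mathcal S$ with
$$
S-B\odot S\geq0\,,\qquad\dim\ker(I-S)\geq n\,.
$$

Define $\Gamma_{\alpha\beta}=(S-B\odot S)_{\alpha\beta}/(t_\alpha t_\beta)$.
Then $\Gamma\geq0$ and $S=K\odot\Gamma$. From $S\leq K$ we get
$\Gamma_{\alpha\alpha}\leq1$. Consequently
$$
T:=\Gamma\odot S\,\leq\,\Gamma\odot I\,\leq\,I\,.
$$
The entries $T_{\alpha\beta}=K_{\alpha\beta}\Gamma_{\alpha\beta}^2$ are
non-negative. Applying the Perron-Frobenius theorem to each irreducible block
of $T$, we find numbers $\psi_\alpha>0$ with
$\sum_\beta T_{\alpha\beta}\psi_\beta\leq\psi_\alpha$. If $Sf=f$, then by the
Cauchy-Schwarz inequality
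$$
f_\alpha^2=\Big(\sum_\beta K_{\alpha\beta}\Gamma_{\alpha\beta}f_\beta\Big)^2
\leq\Big(\sum_\beta T_{\alpha\beta}\psi_\beta\Big)
\sum_\beta K_{\alpha\beta}\frac{f_\beta^2}{\psi_\beta}
\leq\psi_\alpha\sum_\beta K_{\alpha\beta}\frac{f_\beta^2}{\psi_\beta}\,.
$$
Choose linearly independent $f^1,\dots,f^n\in\ker(I-S)$ and set
$g_\alpha=\psi_\alpha^{-1/2}(f^1_\alpha,\dots,f^n_\alpha)^T$. The last
inequality, applied to all linear combinations of the $f^i$, is \eqref{subsol}.
\end{proof}

\noindent We now transfer this to the sphere.

\begin{Lemma}\label{square}
Let $W>0$ be continuous and let $G_W$ have at least $n$ eigenvalues larger
than $1$. Then there is a bounded measurable function $F$ on $\Sp^3$, whose
values are positive semi-definite $n\times n$ matrices of rank at most one,
such that $\int F\,d\sigma$ is positive definite and $F\leq W\,GF$ on $\Sp^3$.
\end{Lemma}

\begin{proof}
Let $k_r(\xi,\eta)=r/(2-2r\,\xi\cdot\eta)$. As $r\uparrow1$ these kernels
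increase to $|\xi-\eta|^{-2}$, and by the Schur test the corresponding
operators converge to $G$ in norm. Fix $r<1$ such that the kernel
$W(\xi)^{1/2}\,rk_r(\xi,\eta)\,W(\eta)^{1/2}$ still has $n$ eigenvalues larger
than $1$.

Divide $\Sp^3$ into finitely many sets $\Omega_\alpha$ of measure
$\sigma_\alpha>0$. Pick $\xi_\alpha\in\Omega_\alpha$ and put
$W_\alpha=\inf_{\Omega_\alpha}W$ and $\mu_\alpha=W_\alpha\sigma_\alpha$. If the
diameters of the $\Omega_\alpha$ are small enough, uniform continuity shows that
$$
rk_r(\xi_\alpha,\xi_\beta)\leq k_r(\xi,\eta)\leq|\xi-\eta|^{-2}\,,
\qquad\xi\in\Omega_\alpha,\ \eta\in\Omega_\beta\,,
$$
and that the matrix
$K_{\alpha\beta}=\sqrt{\mu_\alpha\mu_\beta}\;rk_r(\xi_\alpha,\xi_\beta)$ has $n$
eigenvalues larger than $1$. Take $g_\alpha$ from Lemma \ref{finite} and let
$F$ be equal to
$F_\alpha=\sigma_\alpha^{-1}\sqrt{\mu_\alpha}\,g_\alpha g_\alpha^T$ on
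$\Omega_\alpha$. Then $\int F\,d\sigma$ is positive definite, and
\eqref{subsol} gives for $\xi\in\Omega_\alpha$
\[
F(\xi)\leq W_\alpha\sum_\beta rk_r(\xi_\alpha,\xi_\beta)\,\sigma_\beta F_\beta
\leq W(\xi)\,(GF)(\xi)\,.\qedhere
\]
\end{proof}

\noindent The second ingredient is the following inequality.

\begin{Lemma}\label{matrix}
Let $F$ be a bounded measurable function on $\Sp^3$ with values in the
positive semi-definite $n\times n$ matrices, and let $\int F\,d\sigma$ be
positive definite. Then $U=GF$ satisfies
\begin{equation}\label{matineq}
\int_{\Sp^3}\tr\,\big[(U^{-1}F)^3\big]\,d\sigma\,\geq\,n\,.
\end{equation}
\end{Lemma}

For $n=1$ this is a form of the sharp trace inequality of Escobar \cite{E} and
Beckner \cite{B}. We shall write the difference of the two sides as the flux of
a vector field on hyperbolic space whose divergence is non-negative. Divergence
identities for a trace-free Hessian are familiar from Obata's method, which is
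used in \cite{E}. The moments \eqref{bm} below are matrix analogues of those of
Besson, Courtois and Gallot \cite{BCG}. In one dimension, total derivatives of
functions of an $n\times n$ matrix were used to prove a sharp eigenvalue bound
in \cite{RS}.

\begin{proof}
Note that $U\geq\frac14\int F\,d\sigma$ on $\overline\B$. If we mollify $F$ by
averaging over rotations, the mollified functions converge in every $L^q$ with
$q<\infty$, and their images under $G$ converge uniformly. We may therefore
assume that $F$ is smooth.

\medskip
\noindent\emph{Step 1: Notation.}
Give $\B$ the hyperbolic metric $\rho^{-2}dy^2$, where $\rho=(1-|y|^2)/2$, and
let $\nabla$ be its Levi-Civita connection. The indices $i,j,k$ refer to the
orthonormal frame $\rho\,\pd_1,\dots,\rho\,\pd_4$, and repeated indices are
summed. For $\eta\in\Sp^3$ put $\phi=\rho\,|y-\eta|^{-2}$ and
$\theta=-\nabla\ln\phi$. Since $-\ln\phi$ is a Busemann function,
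$$
\theta_i\theta_i=1\,,\qquad\nabla_i\theta_j=\delta_{ij}-\theta_i\theta_j\,.
$$
Let $w=\rho U=\int\phi F\,d\sigma$ and define the matrix-valued tensors
\begin{equation}\label{bm}
b_i=w^{-1}\!\int\theta_i\,\phi F\,d\sigma=-w^{-1}\nabla_iw\,,\qquad
m_{ij}=w^{-1}\!\int\theta_i\theta_j\,\phi F\,d\sigma\,,
\end{equation}
and likewise $m_{ijk}$. For matrices we write $X\circ Y=\frac12(XY+YX)$. We set
\begin{gather*}
v=\tfrac12(1-b_kb_k)\,,\qquad
P_{ij}=v\,\delta_{ij}+2(b_i\circ b_j-m_{ij})\,,\qquad C_{ij}=[b_i,b_j]\,,\\
p_k=b_j\circ P_{jk}\,,\quad \hat p_k=[b_j,P_{jk}]\,,\quad
c_k=b_j\circ C_{jk}\,,\quad \hat c_k=[b_j,C_{jk}]\,,\quad
q_k=p_k+\tfrac14\hat c_k\,.
\end{gather*}
Then $P_{ij}=P_{ji}$, $P_{ii}=0$ and $[b_k,v]=c_k$. A product of two tensors
written without indices is fully contracted, for instance $C^2=C_{ij}C_{ij}$
and $p\hat c=p_k\hat c_k$. We also abbreviate
$$
\cub{XYZ}=\tr X_{ij}Y_{ik}Z_{jk}\,,\qquad \Xi=\tr\,[b_i,P_{jk}][b_i,P_{jk}]\,.
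$$

We shall freely use that $\tr(X\circ Y)Z$ is symmetric and $\tr[X,Y]Z$ is
antisymmetric in $X,Y,Z$, and that $[X,\,\cdot\,]$ is a derivation of the
product $\circ$. Expanding the products gives
\begin{align}
X\circ(Y\circ Z)&=Y\circ(X\circ Z)+\tfrac14[[X,Y],Z]\,,\label{A1}\\
\tr(X\circ Y)(Z\circ T)&=\tr(X\circ T)(Z\circ Y)-\tfrac14\tr[X,Z][Y,T]\,.
\label{A2}
\end{align}
Let $(T,t,\hat t)$ stand for $(P,p,\hat p)$ or $(C,c,\hat c)$. The Jacobi
identity reads $[b_i,[b_j,T_{ik}]]=[b_j,\hat t_k]+[C_{ij},T_{ik}]$. Together
with \eqref{A2} it yields
\begin{align}
\tr\,[b_i,T_{jk}][b_j,T_{ik}]&=\tr\hat t^{\,2}-2\cub{CTT}\,,\label{A3}\\
\tr(b_i\circ b_j)(T_{ik}\circ T_{jk})&=
\tr\big(t^2-\tfrac14\hat t^{\,2}\big)+\tfrac12\cub{CTT}\,.\label{A4}
\end{align}

\medskip
\noindent\emph{Step 2: Derivatives.}
Put $D_iX=\nabla_iX-\frac12[b_i,X]$. This operation obeys the Leibniz rule,
and $\tr D_iX=\nabla_i\tr X$. Differentiating \eqref{bm} we find
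$$
D_ib_j=\delta_{ij}+b_i\circ b_j-2m_{ij}\,,\qquad
D_km_{ij}=b_k\circ m_{ij}+\delta_{ki}b_j+\delta_{kj}b_i-3m_{ijk}\,.
$$
The first equation can be written as
\begin{equation}\label{Db}
D_ib_j=P_{ij}-b_i\circ b_j+(1-v)\delta_{ij}\,,\qquad D_ib_i=3-2v\,.
\end{equation}
By \eqref{A1} we have
$b_j\circ(b_k\circ b_j)=b_k-2v\circ b_k-\frac14\hat c_k$. Therefore
\begin{equation}\label{Dv}
D_kv=-b_j\circ D_kb_j=-q_k-v\circ b_k\,.
\end{equation}
Modulo terms symmetric in $i$ and $k$, the tensor $D_kP_{ij}$ equals
$$
\delta_{ij}D_kv-2\,b_k\circ(D_ib_j+m_{ij}-\delta_{ij})
=\delta_{ij}D_kv-b_k\circ(P_{ij}-v\delta_{ij})\,.
$$
In view of \eqref{Dv} this means that
\begin{equation}\label{DP}
D_kP_{ij}-D_iP_{kj}=b_i\circ P_{kj}-b_k\circ P_{ij}
+\delta_{kj}q_i-\delta_{ij}q_k\,.
\end{equation}
Equation \eqref{Db} also gives
\begin{equation}\label{DC}
\begin{split}
D_iC_{jk}={}&[b_j,P_{ik}]-[b_k,P_{ij}]-2\,b_i\circ C_{jk}\\
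&-b_j\circ C_{ik}+b_k\circ C_{ij}+\delta_{ij}c_k-\delta_{ik}c_j\,.
\end{split}
\end{equation}
From \eqref{DP} and \eqref{DC} we obtain
\begin{equation}\label{contr}
D_iP_{ik}=2p_k+\tfrac34\hat c_k\,,\qquad D_iC_{ik}=\hat p_k\,,\qquad
D_iC_{jk}=D_jC_{ik}-D_kC_{ij}\,.
\end{equation}
Finally, the scalar one-form $-\nabla\ln\rho$ has components $y_i$, and
$\nabla_iy_j=(1-\rho)\delta_{ij}-y_iy_j$. Put $a_i=b_i-y_i$. Then
$C_{ij}=[a_i,a_j]$ and $v=\rho-ya-\frac12a^2$, so that
\begin{equation}\label{Da}
D_ia_j=P_{ij}-a_i\circ a_j-y_ia_j-y_ja_i+(ya+\tfrac12a^2)\,\delta_{ij}\,.
\end{equation}

\medskip
\noindent\emph{Step 3: Six vector fields.}
Define
\begin{align*}
J^0_i&=\tr(P_{ik}a_k-\tfrac12a_ia^2)\,,&
J^1_i&=\tr v\,(p_i-\tfrac14\hat c_i)\,,&
J^2_i&=\tr(\tfrac12b_iP^2-P_{ik}p_k)\,,\\
J^3_i&=\tr(C_{ik}c_k-\tfrac14b_iC^2)\,,&
J^4_i&=\tr P_{ik}\hat c_k\,,&
J^5_i&=\tr C_{ik}\hat p_k\,.
\end{align*}
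We claim that
\begin{align}
\dv J^0&=\tr\big(P^2-\tfrac12C^2\big)\,,\label{J0}\\
\dv J^1&=\tr\big(vP^2-vC^2-p^2+c^2+\tfrac1{16}\hat c^2\big)\,,\label{J1}\\
\dv J^2&=\tr\big((2v-\tfrac12)P^2+p^2-\tfrac12p\hat c-\tfrac14\hat p^2\big)
-\tfrac14\Xi-\cub{PPP}+\cub{CPP}\,,\label{J2}\\
\dv J^3&=\tr\big((\tfrac14-\tfrac12v)C^2-c^2+\tfrac14\hat c^2+c\hat p\big)
+\cub{PCC}-\tfrac12\cub{CCC}\,,\label{J3}\\
\dv J^4&=\tr\big(\hat p^2-2p\hat c+\tfrac34\hat c^2\big)
-\Xi-4\cub{CPP}-4\cub{PCC}\,,\label{J4}\\
\dv J^5&=\tr\big(\hat p^2-2c\hat p-\tfrac14\hat c^2\big)
+2\cub{CPP}+2\cub{PCC}\,.\label{J5}
\end{align}

\emph{Proof of \eqref{J0}.} We have $\tr\hat c_ka_k=-\tr C^2$, and \eqref{A2}
gives $\tr(a_i\circ a_j)(a_i\circ a_j)=\tr(a^2a^2+\frac14C^2)$. Hence
\eqref{contr} and \eqref{Da} imply
\begin{align*}
\nabla_i\tr P_{ik}a_k&=\tr\big(P^2+P_{ij}a_ia_j-\tfrac34C^2\big)\,,\\
\nabla_i\tr a_ia^2&=\tr\big((a^2+2ya)a^2+2(a_i\circ a_j)D_ia_j\big)
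=\tr\big(2P_{ij}a_ia_j-\tfrac12C^2\big)\,.
\end{align*}

\emph{Proof of \eqref{J1}.} By \eqref{A1},
$P_{ij}\circ(b_i\circ b_j)=b_j\circ p_j+\frac14[b_j,\hat p_j]$. By
\eqref{contr} and the symmetry of $D_ib_j$, we have
$D_i\hat c_i=-[b_j,\hat p_j]$. Using \eqref{Db} and \eqref{contr} we get
$$
D_i(p_i-\tfrac14\hat c_i)=P^2+b_j\circ(p_j+\tfrac34\hat c_j)\,.
$$
With \eqref{Dv} this gives
$\dv J^1=\tr\big(vP^2-p^2+\frac1{16}\hat c^2+(v\circ b_k)\hat c_k\big)$. The
last term is
$$
\tr C_{jk}[v\circ b_k,b_j]=-\tr C_{jk}(c_j\circ b_k+v\circ C_{jk})
=\tr(c^2-vC^2)\,.
$$

\emph{Proof of \eqref{J2}.} By the Leibniz rule and \eqref{Db}, \eqref{DP},
\eqref{contr},
\begin{align*}
\dv J^2&=\tr\Big(\tfrac12(3-2v)P^2+(b_i\circ P_{jk})(D_iP_{jk}-D_jP_{ik})\\
&\qquad\quad-(2p+\tfrac34\hat c)\,p-(D_ib_j)(P_{ik}\circ P_{jk})\Big)\\
&=\tr\Big(\tfrac12P^2-p^2-\tfrac12p\hat c+(b_i\circ P_{jk})(b_j\circ P_{ik})
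-(b_i\circ P_{jk})(b_i\circ P_{jk})\\
&\qquad\quad+(b_i\circ b_j)(P_{ik}\circ P_{jk})\Big)-\cub{PPP}\,.
\end{align*}
It remains to insert \eqref{A4} and the following two cases of \eqref{A2}:
\begin{align*}
\tr(b_i\circ P_{jk})(b_j\circ P_{ik})&=\tr p^2+\tfrac12\cub{CPP}\,,\\
\tr(b_i\circ P_{jk})(b_i\circ P_{jk})&=\tr(1-2v)P^2+\tfrac14\Xi\,.
\end{align*}

\emph{Proof of \eqref{J3}.} In the same way,
$$
\dv J^3=\tr\Big(c\hat p-\tfrac14(3-2v)C^2+(D_ib_j)(C_{ik}\circ C_{jk})
+(b_i\circ C_{jk})(D_jC_{ik}-\tfrac12D_iC_{jk})\Big)\,.
$$
The last term vanishes by the third identity in \eqref{contr}. Now apply
\eqref{Db} and \eqref{A4}.

\emph{Proof of \eqref{J4}.} We have
$$
\dv J^4=\tr\big(2p\hat c+\tfrac34\hat c^2+P_{ik}[D_ib_j,C_{jk}]
+P_{ik}[b_j,D_iC_{jk}]\big)\,.
$$
Put $e=\tr P_{ik}(b_j\circ[b_i,C_{jk}])$. By \eqref{Db},
$$
\tr P_{ik}[D_ib_j,C_{jk}]=-2\cub{CPP}-\tr p\hat c-e\,.
$$
Next we insert \eqref{DC} into $\tr P_{ik}[b_j,D_iC_{jk}]$. By \eqref{A3} the
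first two terms of \eqref{DC} contribute $-\Xi+\tr\hat p^2-2\cub{CPP}$. The
terms $b_j\circ C_{ik}$ and $\delta_{ik}c_j$ contribute nothing. The commutator
of $b_j$ with the remaining three terms is
$$
4\,C_{ij}\circ C_{jk}-2\,b_i\circ\hat c_k-b_k\circ\hat c_i
+b_j\circ[b_i,C_{jk}]\,,
$$
which contributes $-4\cub{PCC}-3\tr p\hat c+e$. The sum is \eqref{J4}.

\emph{Proof of \eqref{J5}.} We have
$$
\dv J^5=\tr\big(\hat p^2+C_{ik}[D_ib_j,P_{jk}]+C_{ik}[b_j,D_iP_{jk}]\big)\,.
$$
Put $e'=\tr C_{ik}(b_j\circ[b_i,P_{jk}])$. By \eqref{Db} the second term
contributes $2\cub{CPP}-\tr c\hat p-e'$. Since $C_{ik}$ is antisymmetric,
\eqref{DP} allows us to replace $D_iP_{jk}$ in the third term by
$\delta_{ij}q_k-b_i\circ P_{jk}$. The commutator of $b_j$ with this tensor is
$$
2\,C_{ij}\circ P_{jk}-b_i\circ\hat p_k+b_j\circ[b_i,P_{jk}]
+\tfrac14[b_i,\hat c_k]\,,
$$
which contributes $2\cub{PCC}-\tr c\hat p+e'-\frac14\tr\hat c^2$. This proves
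\eqref{J5}.

\smallskip
Now let
$$
J=\tfrac12J^0+J^1+J^2+J^3-\tfrac14J^4+\tfrac12J^5\,.
$$
In this combination $\Xi$ and all terms containing $p,\hat p,c,\hat c$ cancel,
and we are left with
\begin{equation}\label{divJ}
\dv J=\tr\big(3vP^2-\tfrac32vC^2\big)
-\cub{PPP}+3\cub{CPP}+3\cub{PCC}-\tfrac12\cub{CCC}\,.
\end{equation}

\medskip
\noindent\emph{Step 4: The divergence of $J$ is non-negative.}
Fix a point of $\B$ and equip $\R^n$ with the scalar product $(x,z)_w=x^Twz$.
Then $b_i$ and $m_{ij}$ are self-adjoint. Hence the block matrices
$\bP=(P_{ij})$ and $\bC=(C_{ij})$ are self-adjoint on $\R^4\otimes\R^n$. We
write $\Tr$ for the trace on this space, identify $v$ with $I\otimes v$, and put
$$
\Phi(\bX)=\Tr\,(3v\bX^2-\bX^3)\,.
$$
We have $\Tr v\bC^2=-\tr vC^2$ and $\Tr v\bP\bC=\Tr v\bC\bP=0$, as well as
\begin{gather*}
\Tr\bP^3=\cub{PPP}\,,\qquad\Tr\bC\bP^2=-\cub{CPP}\,,\\
\Tr\bP\bC^2=-\cub{PCC}\,,\qquad\Tr\bC^3=\cub{CCC}\,.
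\end{gather*}
Therefore \eqref{divJ} says that
\begin{equation}\label{divPhi}
\dv J=\Phi(\bP+\bC)-\tfrac12\,\Phi(\bC)\,.
\end{equation}

The blocks of $v-\bP-\bC$ are $2(m_{ij}-b_ib_j)$. For $x_1,\dots,x_4\in\R^n$
and $z=b_jx_j$ we have
$$
\big(x_i,(m_{ij}-b_ib_j)x_j\big)_w
=\int\big|F^{1/2}(\theta_ix_i-z)\big|^2\,\phi\,d\sigma\geq0\,.
$$
Thus $\bP+\bC$ belongs to the convex set of self-adjoint $\bX=(X_{ij})$ with
$\bX\leq v$ and $X_{ii}=0$. On this set $\Phi(\bX)=\Tr(v-\bX)^3-4\tr v^3$, which
is a convex function of $\bX$.

Identify $\R^4$ with the quaternions. Let $L_1,L_2,L_3$ and $R_1,R_2,R_3$ be the
left and right multiplications by the imaginary units, and let $L_0=R_0=I$. The
sixteen matrices $L_\mu R_\nu$ form a basis of the $4\times4$ matrices, and all
but $L_0R_0$ are trace-free. Those with exactly one index equal to zero span
the antisymmetric matrices. Those with $\mu,\nu\geq1$ span the symmetric
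trace-free matrices. Accordingly $\bC=\bC_L+\bC_R$, where $\bC_L$ involves only
$L_1,L_2,L_3$ and $\bC_R$ only $R_1,R_2,R_3$. Each mixed term in
$\Phi(\bC_L+\bC_R)$ contains exactly one factor $\bC_L$ or exactly one factor
$\bC_R$, so its trace vanishes. Hence
$$
\Phi(\bC)=\Phi(\bC_L)+\Phi(\bC_R)\,.
$$
Since left and right multiplications commute and $R_1,R_2,R_3$ anticommute,
$$
\bC_L=\frac14\sum_{\nu=0}^3R_\nu(\bP+\bC)R_\nu^{-1}\,.
$$
These conjugations are orthogonal and fix $v$, so convexity gives
$\Phi(\bC_L)\leq\Phi(\bP+\bC)$. The same holds for $\bC_R$. By \eqref{divPhi}
we conclude that $\dv J\geq0$.

\medskip
\noindent\emph{Step 5: The flux of $J$.}
Let $A_i=-U^{-1}\pd_iU$, which is smooth on $\overline\B$. Then $a_i=\rho A_i$
and $\nabla_ia_j=\rho^2\pd_iA_j-y_ia_j-y_ja_i+ya\,\delta_{ij}$. Comparison with
\eqref{Da} gives
$$
P_{ij}=\rho^2\,\Pi_{ij}\,,\qquad
\Pi_{ij}=\pd_iA_j+A_jA_i-\tfrac12A^2\delta_{ij}\,.
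$$
Moreover $b_i=y_i+O(\rho)$, $C_{ij}=O(\rho^2)$, $\hat c_k=O(\rho^3)$,
$\hat p_k=O(\rho^3)$ and $v=\rho(1-yA)+O(\rho^2)$. It follows that
$J^2,\dots,J^5$ and $\tr v\hat c_i$ are $O(\rho^4)$. The hyperbolic area element
of the sphere $|y|=r$ is $\rho^{-3}r^3d\xi$. As $r\uparrow1$, the outward flux of
$J$ through this sphere therefore tends to
\begin{equation}\label{flux}
\int_{\Sp^3}\tr\Big(\tfrac12\Pi_{rk}A_k-\tfrac14A_rA^2+(1-A_r)\Pi_{rr}\Big)
\,d\xi\,,
\end{equation}
where the index $r$ denotes the radial component and is not summed.

On $\Sp^3$ put $H=A_r$. By \eqref{bc}, $1-H=U^{-1}F$. Let $A'=(A_\alpha)$ be the
tangential part of $A$, and let $\nabla'$ and $\dv'$ refer to the round metric.
The tangential trace of $\pd_iA_j$ is $\dv'A'+3H$, and its
$(\alpha,r)$-component is $\nabla'_\alpha H-A_\alpha$. As $\Pi$ is symmetric and
trace-free,
$$
\Pi_{rr}=-\dv'A'-3H+\tfrac32H^2+\tfrac12A'^2\,,\qquad
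\Pi_{r\alpha}=\nabla'_\alpha H-(1-H)A_\alpha\,.
$$
When we substitute this into \eqref{flux}, the terms containing $A'^2$ cancel
and the integrand becomes
$$
\dv'\,\tr\big((\tfrac12H-1)A'\big)+\tr\big((1-H)^3-1\big)\,.
$$
Thus \eqref{flux} equals
$2\pi^2\big(\int\tr[(U^{-1}F)^3]\,d\sigma-n\big)$. It is non-negative by Step 4
and the divergence theorem.
\end{proof}

We can now prove \eqref{goal}. Take $F$ from Lemma \ref{square} and let $U=GF$.
At each $\xi\in\Sp^3$ the matrix $U^{-1/2}FU^{-1/2}$ has rank at most one and
lies between $0$ and $W(\xi)I$. Hence $\tr[(U^{-1}F)^3]\leq W^3$, and Lemma
\ref{matrix} gives $n\leq\int W^3\,d\sigma$. This establishes \eqref{sharp}.

To see that the bound is optimal, let $\alpha>1$. The potential $\alpha j$
corresponds to $W=\alpha$, and $G1=1$. So the form of $\sqrt{-\Delta}-\alpha j$
is negative on some $u\in C_0^\infty(\R^3)$. Let
$V=\alpha\sum_{i=1}^nj(\cdot-x_i)$ and let all mutual distances of the points
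$x_i$ tend to infinity. The off-diagonal matrix elements of $\sqrt{-\Delta}-V$
between the functions $u(\cdot-x_i)$ tend to zero, while the diagonal ones stay
below a negative constant. Hence eventually $N(\sqrt{-\Delta}-V)\geq n$. At the
same time $(2\pi^2)^{-1}\int V^3dx\to n\alpha^3$. Letting $\alpha\downarrow1$
finishes the proof of Theorem \ref{main}. \qed

\section{Application}\label{appl}

We turn to two boundary value problems in dimension four. The first is the
Laplacian $H_V$ in the half-space $\R^4_+=\R^3\times(0,\infty)$ with a Robin
boundary condition, defined by the form
$$
\int_{\R^4_+}|\nabla u|^2\,dx\,dx_4-\int_{\R^3}V(x)\,|u(x,0)|^2\,dx\,,
\qquad u\in H^1(\R^4_+)\,.
$$
Frank and Laptev \cite{FL} bounded $N(H_V)$ by a multiple of $\int V_+^3\,dx$
and placed the best constant between $3L^{cl}$ and $6.07\,L^{cl}$.

The second is the weighted Steklov problem
\begin{equation}\label{steklov}
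\Delta u=0\ \text{ in }\B\,,\qquad \pd_ru+u=\Lambda\,W u\ \text{ on }\Sp^3\,,
\end{equation}
where $W>0$ is smooth. Its eigenvalues
$\Lambda_1(W)\leq\Lambda_2(W)\leq\dots$ are those of the conformally covariant
Dirichlet-to-Robin map of any metric on $\overline\B$ which is conformal to
$dy^2$ and equals $W^2dy^2$ on the boundary. The boundary volume of such a metric
is $\int W^3d\xi$. Minimizing $\Lambda_k$ at fixed boundary volume is the
boundary analogue of the problem defining the higher Yamabe invariants of Ammann
and Humbert \cite{AH}. Extremal metrics for this map are studied in \cite{P}.
For $k=1$ the minimum is given by the trace inequality of \cite{E,B}.

\begin{Theorem}\label{boundary}
{\rm(a)} For every real-valued $V\in L^3(\R^3)$,
$$
N(H_V)\leq\frac1{2\pi^2}\int_{\R^3}V_+^3\,dx\,,
$$
and the constant is optimal.

\noindent{\rm(b)} For every $k\geq1$,
$$
\inf_W\ \Lambda_k(W)\Big(\int_{\Sp^3}W^3\,d\xi\Big)^{1/3}=(2\pi^2k)^{1/3}\,.
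$$
\end{Theorem}

\begin{Remark}
The even part of $-\Delta-V(x)\delta(x_4)$ in $L^2(\R^4)$ is unitarily
equivalent to $H_{V/2}$, and the odd part is non-negative. The optimal constant
for this operator is therefore $1/(16\pi^2)$.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{boundary}]
It is shown in \cite[Thm.~3.2]{FL} that $N(H_V)=N(\sqrt{-\Delta}-V)$ whenever
$V$ is form-compact relative to $\sqrt{-\Delta}$. So (a) follows from Theorem
\ref{main}.

By \eqref{bc}, the numbers $1/\Lambda_k(W)$ are the eigenvalues of $G_W$. If
$\Lambda>\Lambda_k(W)$, then $G_{\Lambda W}$ has at least $k$ eigenvalues larger
than $1$, and \eqref{goal} gives $\Lambda^3\int W^3d\xi\geq2\pi^2k$. This is the
lower bound in (b). Conversely, for any $\varepsilon>0$ Theorem \ref{main}
provides $0\leq W\in L^3(\Sp^3)$ with $\int W^3d\sigma<k+\varepsilon$ such that
$G_W$ has at least $k$ eigenvalues larger than $1$. Both properties persist
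under small perturbations in $L^3$, so $W$ can be chosen smooth and positive.
Then $\Lambda_k(W)<1$, which gives the upper bound.
\end{proof}

\begin{thebibliography}{HKRV}
\small

\bibitem[AM]{AM} J.~Agler, J.~E.~McCarthy, Complete Nevanlinna-Pick kernels,
\emph{J. Funct. Anal.} {\bf 175} (2000), 111--124.

\bibitem[AH]{AH} B.~Ammann, E.~Humbert, The second Yamabe invariant,
\emph{J. Funct. Anal.} {\bf 235} (2006), 377--412.

\bibitem[B]{B} W.~Beckner, Sharp Sobolev inequalities on the sphere and the
Moser-Trudinger inequality, \emph{Ann. of Math.} {\bf 138} (1993), 213--242.

\bibitem[BCG]{BCG} G.~Besson, G.~Courtois, S.~Gallot, Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative,
\emph{Geom. Funct. Anal.} {\bf 5} (1995), 731--799.

\bibitem[CR]{CR} T.~Carvalho Corso, T.~Ried, On a variational problem related
to the Cwikel-Lieb-Rozenblum and Lieb-Thirring inequalities, arXiv:2403.04347.

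\bibitem[C]{C} M.~Cwikel, Weak type estimates for singular values and the number
of bound states of Schr\"odinger operators, \emph{Ann. of Math.} {\bf 106}
(1977), 93--100.

\bibitem[D]{D} I.~Daubechies, An uncertainty principle for fermions with
generalized kinetic energy, \emph{Comm. Math. Phys.} {\bf 90} (1983), 511--520.

\bibitem[E]{E} J.~F.~Escobar, Sharp constant in a Sobolev trace inequality,
\emph{Indiana Univ. Math. J.} {\bf 37} (1988), 687--698.

\bibitem[F]{F} K.~Fan, Invariant subspaces of certain linear operators,
\emph{Bull. Amer. Math. Soc.} {\bf 69} (1963), 773--777.

\bibitem[FGL]{FGL} R.~L.~Frank, D.~Gontier, M.~Lewin, Optimizers for the
finite-rank Lieb-Thirring inequality, arXiv:2109.05984.

\bibitem[FL]{FL} R.~L.~Frank, A.~Laptev, Spectral inequalities for
Schr\"odinger operators with surface potentials, arXiv:0711.3473.

\bibitem[GGM]{GGM} V.~Glaser, H.~Grosse, A.~Martin, Bounds on the number of
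eigenvalues of the Schr\"odinger operator, \emph{Comm. Math. Phys.} {\bf 59}
(1978), 197--212.

\bibitem[HKRV]{HKRV} D.~Hundertmark, P.~Kunstmann, T.~Ried, S.~Vugalter,
Cwikel's bound reloaded, \emph{Invent. Math.} {\bf 231} (2023), 111--167.

\bibitem[LZ]{LZ} Z.~Li, X.~Zeng, Critical optimizers for the finite-rank
fractional Lieb-Thirring inequality, arXiv:2610.41148.

\bibitem[L1]{L1} E.~H.~Lieb, Bounds on the eigenvalues of the Laplace and
Schroedinger operators, \emph{Bull. Amer. Math. Soc.} {\bf 82} (1976), 751--753.

\bibitem[L2]{L2} E.~H.~Lieb, Sharp constants in the Hardy-Littlewood-Sobolev
and related inequalities, \emph{Ann. of Math.} {\bf 118} (1983), 349--374.

\bibitem[LT]{LT} E.~H.~Lieb, W.~Thirring, Inequalities for the moments of the
eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev
inequalities, in: \emph{Studies in Mathematical Physics}, Princeton University
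Press, 1976, 269--303.

\bibitem[O]{O} OpenAI, Sharp one-dimensional Lieb-Thirring constants, preprint
(2026), github.com/openai/math.

\bibitem[P]{P} S.~P\'erez-Ayala, Existence and regularity of extremal metrics
for the conformal Dirichlet-to-Robin map, arXiv:2607.27489.

\bibitem[RS]{RS} L.~Read, M.~R.~Schulz, The sharp one-dimensional Lieb-Thirring
inequality for the sum of eigenvalues, arXiv:2609.10478.

\bibitem[R]{R} G.~V.~Rozenblum, Distribution of the discrete spectrum of
singular differential operators, \emph{Dokl. Akad. Nauk SSSR} {\bf 202} (1972),
1012--1015.

\bibitem[X]{X} The sharp Lieb-Thirring inequality in two dimensions at small
exponents, preprint (2026), arXiv:2612.36743.

\end{thebibliography}

\end{document}
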